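\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\dk}{d_{\mathrm K}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ph}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}

\title{Deterministic Approximate Counting for Polynomial\\ Threshold Functions in Fully Polynomial Time}
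\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $\Pr_{x\sim\bits^n}[p(x)\ge 0]$ can be computed \emph{deterministically}, up to an additive $\pm\eps$, in time $\poly(n,1/\eps)$ for every degree-$2$ polynomial $p$. De, Diakonikolas and Servedio achieved time $\poly(n,2^{\tilde O(1/\eps^9)})$, which Kane and Rao later lowered to $\poly(n)\cdot 2^{(1/\eps)^{o(1)}}$. Our algorithm is fully polynomial for every fixed degree $d$. It runs in time $\poly(n^d)\cdot(1/\eps)^{2^{O(d)}}$, over both the Boolean cube and Gaussian space.

The same idea gives an explicit pseudorandom generator for degree-$d$ polynomial threshold functions with seed length $O(d\log n)+2^{O(d)}\log^2(1/\eps)$. As an application of the counting result, we approximate the $k$-th absolute moment of a degree-$2$ polynomial to within a factor $1\pm\eps$ in deterministic time $\poly(n,2^k,1/\eps)$.
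\end{abstract}

\section{Introduction}

For a real polynomial $p$ of degree at most $d$, the Boolean function that accepts $x\in\bits^n$ exactly when $p(x)\ge0$ is called a \emph{degree-$d$ polynomial threshold function} (PTF). Evaluating $p$ at $O(1/\eps^2)$ random points estimates the acceptance probability to within $\pm\eps$. This paper asks whether a deterministic algorithm can do as well, up to a polynomial.

Questions of this kind go back to the work of Ajtai and Wigderson on constant-depth circuits \cite{AW85}. For $d=1$ the answer is yes, even with multiplicative error \cite{GKM+11}. For $d=2$, De, Diakonikolas and Servedio \cite{DDS13} gave an algorithm running in time $\poly(n,2^{\tilde O(1/\eps^9)})$. They obtained time $\poly(n,1/\eps)$ for Gaussian inputs and for ``regular'' polynomials, in which no variable has large influence. De and Servedio \cite{DS14} then handled every degree $d$ in time $O_{d,\eps}(1)\cdot\poly(n^d)$. Both papers pass from the Gaussian problem to the Boolean one through a decision tree of depth at least polynomial in $1/\eps$, and they visit all of its leaves. Servedio and Tan \cite{ST21} derandomized the walk down such a tree, but their running times are still superpolynomial in $1/\eps$.

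Counting algorithms also come from \emph{pseudorandom generators} (PRGs), by trying every seed. Over the cube, Meka and Zuckerman \cite{MZ13} obtained seed length $(d/\eps)^{O(d)}\log n$, Kane \cite{Kan12} obtained $O_d(1)\cdot\poly(1/\eps)\log n$, and Kabanets and Lu \cite{KL18} obtained $2^{O(\sqrt{d\log n})}\log^2(1/\eps)$. For $d=2$, Kane and Rao \cite{KR18} reached $O(\log n+(1/\eps)^{o(1)})$. To our knowledge, the resulting time $\poly(n)\cdot2^{(1/\eps)^{o(1)}}$ is the best previous bound for degree-$2$ counting. Over Gaussian space the known seed lengths are $O_{d,c}(\eps^{-c}\log n)$ for every $c>0$ \cite{Kan14}, $\poly(d,1/\eps,\log n)$ \cite{OST20,KM22}, and, for $d=2$ only, $O(\log^6(1/\eps)\log n\log\log(n/\eps))$ \cite{Kan15}. The recent generator of Chattopadhyay et al.\ \cite{CHL+26} has polylogarithmic seed length, but it is for polynomials that are themselves Boolean-valued, a class that excludes Majority. Thus, as far as we know, not even quasipolynomial time was available for degree-$2$ PTFs over the cube with $\eps=1/n$.

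\subsection{Our contributions.}

Input polynomials have $b$-bit integer coefficients, and time is measured in bit operations. Our main result removes the exponential dependence on the error.

\begin{theorem}[Counting for degree-$2$ PTFs]\label{thm:deg2}
Given a degree-$2$ polynomial $p$ in $n$ variables and $\eps>0$, a deterministic algorithm finds, in time $\poly(n,b,1/\eps)$, a number $v$ with $|v-\Pr_{x\sim\bits^n}[p(x)\ge0]|\le\eps$.
\end{theorem}

No regularity is assumed, and the method works in every degree.

\begin{theorem}[Counting for degree-$d$ PTFs]\label{thm:degd}
Given a degree-$d$ polynomial $p$ in $n$ variables and $0<\eps\le1/2$, a deterministic algorithm estimates $\Pr_{x\sim\bits^n}[p(x)\ge0]$ to within $\pm\eps$ in time
\[
\poly(n^d,b)\cdot(1/\eps)^{2^{O(d)}}.
\]
The same holds for $\Pr_{x\sim\mathcal N(0,1)^n}[p(x)\ge0]$.
\end{theorem}

This keeps the fixed polynomial dependence on $n^d$ from \cite{DS14}, and it replaces the factor $O_{d,\eps}(1)$ by a polynomial in $1/\eps$. If the algorithm may not look at $p$, we lose one logarithm in the exponent.

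\begin{theorem}[A PRG for degree-$d$ PTFs]\label{thm:prg}
For all $n,d$ and $0<\eps\le1/2$ there is an explicit generator $G$ with outputs in $\bits^n$ and seed length
\[
O(d\log n)+2^{O(d)}\log^2(1/\eps)
\]
such that $|\Pr_s[p(G(s))\ge0]-\Pr_{x\sim\bits^n}[p(x)\ge0]|\le\eps$ for every real polynomial $p$ of degree at most $d$. There is a generator with the same seed length for $\mathcal N(0,1)^n$.
\end{theorem}

\noindent{\bf Discussion.} For $d\ge2$, multiplicative approximation would decide Max-Cut, so additive error is the appropriate goal \cite{DDS13}. Applying Theorem~\ref{thm:deg2} to the cut polynomial, we can estimate the fraction of cuts of at least a given size, in any graph, to within $\pm1/\poly(n)$ in deterministic polynomial time.

We have not optimized the exponent in Theorem~\ref{thm:deg2}, and it is large. The exponent of $1/\eps$ in Theorem~\ref{thm:degd} is exponential in $d$. Theorem~\ref{thm:prg} improves the earlier generators for every fixed $d\ge2$. It does not improve the generator of \cite{GKM18} for $d=1$, and for large $d$ and moderate $\eps$ the Gaussian generators of \cite{OST20,KM22} remain better.

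\medskip
\noindent{\bf Estimating moments.} The algorithm of \cite{DDS13} for the $k$-th absolute moment of a quadratic has running time doubly exponential in $k$ and exponential in $1/\eps$. We save an exponential in both parameters.

\begin{theorem}\label{thm:moments}
Given a degree-$d$ polynomial $p$, an integer $k\ge1$ and $0<\eps\le1/2$, a deterministic algorithm approximates $\E_{x\sim\bits^n}[|p(x)|^k]$ to within a factor $1\pm\eps$ in time $\poly(n^d,b)\cdot(2^k/\eps)^{2^{O(d)}}$. For $d=2$ this is $\poly(n,b,2^k,1/\eps)$.
\end{theorem}

\subsection{Techniques.}

Our proof of Theorem~\ref{thm:deg2} does not pass through Gaussian space. It derandomizes the sampling algorithm directly, filling in an $N\times n$ table of sample points one column at a time. The key fact is that for any two assignments $u,v$ to the first $k$ variables,
\begin{equation}\label{eq:key}
\text{the polynomial } z\mapsto p(u,z)-p(v,z) \text{ has degree at most } d-1.
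\end{equation}
We bound the error caused by a column by a quadratic form in its signs. The form is designed so that each coefficient depends only on the distributions of differences as in (\ref{eq:key}). The algorithm for degree $d-1$ can therefore estimate the coefficients, and a greedy choice of signs makes the form small.

Several ingredients here are old. Lowering the degree by Cauchy--Schwarz and differencing is the method of Babai, Nisan and Szegedy \cite{BNS92}, and of Viola's generator for polynomials over finite fields \cite{Vio09}. Greedy selection of a sample with respect to a kernel appears in kernel herding \cite{CWS10} and in the coresets of Karnin and Liberty \cite{KaL19}. Bounding partial sums through dyadic intervals is the Rademacher--Menshov device. Our contribution is to combine them through a translation-invariant kernel, so that the kernel can be evaluated by recursion on the degree.

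This gives time $(nb/\eps)^{O(2^d)}$. To obtain Theorem~\ref{thm:degd} we first hash the $n$ variables, with pseudorandom signs, to $(d/\eps)^{O(d)}$ new variables. Kane and Rao \cite{KR18} used such a reduction for $d=2$. We prove one for all $d$, following the bucket-by-bucket replacement argument of \cite{MZ13} and the regularity lemmas of \cite{DSTW10,HKM14}.

For Theorem~\ref{thm:prg} we run Nisan's generator \cite{Nis92} with $2d$-wise independent hash functions instead of pairwise independent ones. We show that it then fools $\exp(\sqrt{-1}\,p(x))$ for every real degree-$d$ polynomial $p$. Each use of Cauchy--Schwarz lowers the degree by one, through (\ref{eq:key}), and consumes two values of the hash function. We pass from exponentials to thresholds by Fourier inversion, as Gopalan, Kane and Meka \cite{GKM18} did for $d=1$.

\subsection{Organization.}

Section~\ref{sec:count} proves Theorem~\ref{thm:deg2} and relies on no outside result. Sections~\ref{sec:reduce}, \ref{sec:prg} and~\ref{sec:moments} prove Theorems~\ref{thm:degd}, \ref{thm:prg} and~\ref{thm:moments}. Appendix~\ref{sec:background} collects definitions and the known results that we use.

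We assume that $n\ge2$ and that $1/\eps\ge2$ is an integer. Polynomials on the cube are multilinear, so there we may take $d\le n$. We write $U$ for a uniform point of the relevant domain and $\dk$ for Kolmogorov distance.

\section{Deterministic approximate counting over $\bits^n$}\label{sec:count}

\subsection{Intuition.}

Suppose we hold $N$ prefixes of length $k-1$. If we choose one at random and complete it uniformly, we want $p$ to have nearly its true distribution. We must append one sign to each prefix while nearly preserving this property.

Fix the last $n-k$ variables to $z$. Committing to the signs changes the distribution of $p$ by a signed measure $\Delta_z$ on $\Z$, and we would like every ray to have small mass under it. The location of $\Delta_z$ on the line is a degree-$d$ function of $z$, which we cannot yet handle. Its shape, however, is determined by polynomials of degree $d-1$. We therefore control the rays by a quantity that is invariant under translation.

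\subsection{A translation-invariant bound on Kolmogorov distance.}

Fix an integer $L\ge0$ and put $\Lambda=L+1$. For $a\in\Z$ and a finitely supported $\Delta:\Z\to\R$, define
\[
\kappa(a)=\sum_{j=0}^{L}\max\Big\{0,\,1-\frac{|a|}{2^j}\Big\},
\qquad
\En(\Delta)=\sum_{a,a'\in\Z}\Delta(a)\Delta(a')\,\kappa(a-a').
\]
The function $\kappa$ is even, nonnegative and nonincreasing in $|a|$, with $\kappa(0)=\Lambda$. We write $\Delta(I)=\sum_{a\in I}\Delta(a)$.

\begin{lemma}\label{lem:energy}
Suppose that $\Delta(\Z)=0$ and that $\Delta$ is supported within $2^L$ consecutive integers. Then $\Delta([\theta,\infty))^2\le\Lambda\,\En(\Delta)$ for every $\theta\in\Z$.
\end{lemma}

\begin{proof}
For $0\le s<2^L$ and $0\le j\le L$, let $\Pi_{j,s}$ be the partition of $\Z$ into cells of $2^j$ consecutive integers whose left endpoints are congruent to $s$ modulo $2^j$. For uniform $s$, the integers $a,a'$ share a cell with probability $\max\{0,1-|a-a'|/2^j\}$. Hence
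\begin{equation}\label{eq:cells}
\En(\Delta)=\E_s\sum_{j=0}^L\ \sum_{I\in\Pi_{j,s}}\Delta(I)^2 .
\end{equation}
Fix $s$, and let $\theta'$ be the least integer that is at least $\theta$ and congruent to $s$ modulo $2^L$. The binary expansion of $\theta'-\theta$ writes $[\theta,\theta')$ as a disjoint union of at most one cell from each $\Pi_{j,s}$ with $j<L$. The support of $\Delta$ meets at most two cells of $\Pi_{L,s}$, and its total mass is zero. So $\Delta([\theta',\infty))$ is either zero or the mass of a single cell of $\Pi_{L,s}$.

Thus $\Delta([\theta,\infty))$ is a sum of at most $\Lambda$ cell masses, taken from different levels. By Cauchy--Schwarz its square is at most $\Lambda\sum_j\sum_{I\in\Pi_{j,s}}\Delta(I)^2$. Average over $s$ and use (\ref{eq:cells}).
\end{proof}

\subsection{Constructing a sample.}

Let $W(p)$ be the sum of the absolute values of the coefficients of $p$. For a string $u$ we write $ua$ for $u$ followed by the sign $a$.

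\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
{\tt Construct-Sample}

\smallskip
{\bf Input:} A multilinear polynomial $p$ in $n$ variables with integer coefficients, and $\eps$.

{\bf Output:} A list of points of $\bits^n$.
\begin{enumerate}
\item If $p$ is constant, return a list consisting of one arbitrary point.
\item Set $L=\lceil\log_2(2W(p)+1)\rceil$, $\Lambda=L+1$ and $N=(n\Lambda/\eps)^2$, and define $\kappa$ using this $L$. Let $u_1,\dots,u_N$ be empty strings.
\item For $k=1,\dots,n$:
\begin{enumerate}
\item For all $u,v\in\{u_ia: i\in[N],\ a\in\bits\}$, call {\tt Construct-Sample} on the polynomial $p(u,\cdot)-p(v,\cdot)$ with error $1/(4N)$. Let $\widetilde K(u,v)$ be the average of $\kappa(p(u,z)-p(v,z))$ over the points $z$ in the returned list.
\item For $i,j\in[N]$ set $\widetilde M_{ij}=\frac14\sum_{a,a'\in\bits}aa'\,\widetilde K(u_ia,u_ja')$.
\item For $i=1,\dots,N$ in turn, choose $\sigma_i\in\bits$ so that $\sigma_i\sum_{j<i}\sigma_j\widetilde M_{ij}\le0$.
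\item Replace each $u_i$ by $u_i\sigma_i$.
\end{enumerate}
\item Return $u_1,\dots,u_N$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{theorem}\label{thm:sample}
On a polynomial $p$ of degree at most $d$, {\tt Construct-Sample} runs in time $(nb/\eps)^{O(2^d)}$. A uniformly random entry $X$ of its output satisfies $\dk(p(X),p(U))\le\eps$.
\end{theorem}

Theorem~\ref{thm:deg2} follows by taking $d=2$ and reporting the fraction of listed points at which $p\ge0$.

\subsection{Proof of Theorem~\ref{thm:sample}.}

\noindent{\bf Correctness.} We use induction on the degree, constant polynomials being trivial. Every monomial that avoids the first $k$ variables cancels in $p(u,\cdot)-p(v,\cdot)$, and every other monomial loses at least one variable. This proves (\ref{eq:key}), so the recursive calls are correct.

Fix a round $k$, and let $u_1,\dots,u_N$ be the strings at its start. With $z$ uniform in $\bits^{n-k}$, put
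\[
K(u,v)=\E_z\,\kappa\big(p(u,z)-p(v,z)\big),\qquad
M_{ij}=\frac14\sum_{a,a'\in\bits}aa'\,K(u_ia,u_ja').
\]

\begin{claim}\label{clm:greedy}
The signs chosen in round $k$ satisfy $\sum_{i,j}\sigma_i\sigma_jM_{ij}\le N\Lambda$.
\end{claim}

\begin{proof}
We have $\kappa(a)=\int_0^\Lambda\one[\kappa(a)>t]\,dt$, and each set $\{a:\kappa(a)>t\}$ is an interval. Two distributions at Kolmogorov distance at most $1/(4N)$ give any interval probabilities that differ by at most $1/(2N)$. Hence $|\widetilde K-K|\le\Lambda/(2N)$, and so $|\widetilde M_{ij}-M_{ij}|\le\Lambda/(2N)$. The matrix $M$ is symmetric, and $M_{ii}\le\Lambda/2$ because $K(u,u)=\Lambda$ and $K\ge0$. By Step 3(c),
\[
\sum_{i,j}\sigma_i\sigma_jM_{ij}
=\sum_iM_{ii}+2\sum_i\sigma_i\sum_{j<i}\sigma_jM_{ij}
\le\frac{N\Lambda}2+N(N-1)\frac{\Lambda}{2N}\le N\Lambda.\qedhere
\]
\end{proof}

For $0\le k\le n$, let $X_k$ take its first $k$ coordinates from a random entry of the final list, and let its other coordinates be uniform. Then $X_0$ is uniform and $X_n=X$.

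\begin{claim}\label{clm:round}
$\dk(p(X_k),p(X_{k-1}))\le\Lambda/\sqrt N$.
\end{claim}

\begin{proof}
Condition on the last $n-k$ coordinates being $z$. Writing $\delta_c$ for the point mass at $c$, the law of $p(X_k)$ minus the law of $p(X_{k-1})$ is
\[
\Delta_z=\frac1N\sum_{i=1}^N\Big(\delta_{p(u_i\sigma_i,z)}-\frac12\sum_{a\in\bits}\delta_{p(u_ia,z)}\Big)
=\frac1{2N}\sum_{i=1}^N\sigma_i\sum_{a\in\bits}a\,\delta_{p(u_ia,z)} .
\]
This measure has total mass zero. It is supported in $[-W(p),W(p)]$, which contains at most $2^L$ integers. Expanding $\En$ and using Claim~\ref{clm:greedy}, we get
\[
\E_z\,\En(\Delta_z)=\frac1{N^2}\sum_{i,j}\sigma_i\sigma_jM_{ij}\le\frac\Lambda N.
\]
By Lemma~\ref{lem:energy} and Jensen's inequality, for every $\theta\in\Z$,
\[
\big|\Pr[p(X_k)\ge\theta]-\Pr[p(X_{k-1})\ge\theta]\big|
=\big|\E_z\,\Delta_z([\theta,\infty))\big|
\le\sqrt{\Lambda\,\E_z\,\En(\Delta_z)}\le\frac\Lambda{\sqrt N}.\qedhere
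\]
\end{proof}

Summing over the $n$ rounds gives $\dk(p(X),p(U))\le n\Lambda/\sqrt N=\eps$.

\medskip
\noindent{\bf Runtime analysis.} The recursion has depth at most $d$. Let $\Lambda_0=O(b+d\log n)$ be the value of $\Lambda$ in the top call. A recursive call at most doubles $W(p)$, so $\Lambda\le\Lambda_0+d$ throughout. Put $A=(4n(\Lambda_0+d))^2$ and $R=A^2/\eps^2$, and let $N_j$ be the largest value of $N$ at depth $j$. Then $N_0\le A/\eps^2$ and $N_{j+1}\le AN_j^2$, whence $AN_j\le R^{2^j}$.

A call at depth $j$ makes at most $4nN_j^2\le R^{2^{j+1}}$ calls, so there are $R^{O(2^d)}$ calls in all. Apart from recursion, each call performs exact rational arithmetic in time polynomial in $n^d$ and $R^{2^d}$. Since $R=\poly(n,b,1/\eps)$, the total time is $(nb/\eps)^{O(2^d)}$. \qed

\section{Counting in time with a fixed polynomial dependence on $n^d$}\label{sec:reduce}

A \emph{projection} is a pair $\pi=(h,z)$ with $h:[n]\to[m]$ and $z\in\bits^n$. It maps $y\in\bits^m$ to the point $\pi(y)\in\bits^n$ with $\pi(y)_i=z_iy_{h(i)}$. Composing with $\pi$ does not increase the degree of a polynomial.

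\begin{theorem}\label{thm:project}
For all $n,d,\eps$ there are $m=(d/\eps)^{O(d)}$ and an explicit distribution on projections, sampled from $O(d\log n+\log m)$ random bits, such that every real polynomial $p$ of degree at most $d$ satisfies
\[
\big|\Pr_{\pi,\ y\sim\bits^m}[p(\pi(y))\ge0]-\Pr[p(U)\ge0]\big|\le\eps .
\]
\end{theorem}

Before proving this, we deduce Theorem~\ref{thm:degd}.

\subsection{Proof of Theorem~\ref{thm:degd}, assuming Theorem~\ref{thm:project}.}\label{sec:degd}

\noindent{\bf Boolean inputs.} Apply Theorem~\ref{thm:project} with error $\eps/2$, and enumerate the $n^{O(d)}m^{O(1)}$ projections. For each one, expand $p\circ\pi$ as a multilinear polynomial in $m$ variables. Use Fact~\ref{fact:weights} to replace it by a polynomial with the same signs and $m^{O(d)}$-bit coefficients. These steps take time $\poly(n^d,m^d,b)$. Then use Theorem~\ref{thm:sample} to estimate the acceptance probability to within $\eps/2$, in time
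\[
(m^{O(d)}/\eps)^{O(2^d)}=(d/\eps)^{O(d^22^d)}\le(1/\eps)^{2^{O(d)}}.
\]
Output the average of the estimates.

\medskip
\noindent{\bf Gaussian inputs.} Let $M=8dn/\eps$ and $n'=nM^2$. Define $\Gamma:\bits^{n'}\to\R^n$ by $\Gamma(x)_i=\frac1M\sum_{j=1}^{M^2}x_{ij}$. By Fact~\ref{fact:be}, each coordinate of $\Gamma(U)$ is within Kolmogorov distance $1/M$ of $\mathcal N(0,1)$. When all other coordinates are fixed, the set on which $p\ge0$ is a union of at most $d+1$ intervals. Replacing the coordinates one at a time gives
\begin{equation}\label{eq:gauss}
\big|\Pr[p(\Gamma(U))\ge0]-\Pr_{g\sim\mathcal N(0,1)^n}[p(g)\ge0]\big|\le 2(d+1)n/M\le\eps/2 .
\end{equation}
The polynomial $M^d\cdot(p\circ\Gamma)$ has degree at most $d$ and integer coefficients of $b+O(d\log n')$ bits. Run the Boolean algorithm on it with error $\eps/2$. As $(n')^d=n^{3d}(d/\eps)^{O(d)}$, the time bound has the stated form. \qed

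\subsection{Proof of Theorem~\ref{thm:project}.}

Let $t$ be a power of two, to be fixed later. Set $m=t^4$ and identify $[m]$ with $[t]\times[t^3]$. Take $h=(h_1,h_2)$, where $h_1:[n]\to[t]$ and $h_2:[n]\to[t^3]$ are pairwise independent hash functions, and let $z$ be $4d$-wise independent. The objects $h_1,h_2,z$ are independent of each other and cost $O(d\log n+\log m)$ random bits. Throughout the proof, $x=\pi(y)$ with $y$ uniform.

\subsubsection{A regularity lemma.}

Fix $0<\tau<1/2$. Call a polynomial $q$ \emph{concentrated} if $\Var(q)\le\tau\,\E[q]^2$. Call it \emph{regular} if $\Var(q)>0$ and $\Inf_i(q)\le\tau\Var(q)$ for all $i$. For a node $\rho$ of a decision tree, $p_\rho$ is the corresponding restriction of $p$. The next lemma is a variant of those in \cite{DSTW10,HKM14}, and we include a short proof of the form we need. The tree is used only in the analysis.

\begin{lemma}\label{lem:tree}
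Every polynomial $p$ of degree at most $d$ has a decision tree of depth at most $D=2^{O(d)}\tau^{-3}$ in which a uniform input reaches, with probability at least $1-\tau$, a leaf $\rho$ such that $p_\rho$ is concentrated or regular.
\end{lemma}

\begin{proof}
Call a node \emph{live} if its polynomial is neither concentrated nor regular. Query the most influential variable at each live node, and stop at the other nodes. We may assume that the root is live.

Let $I(q)=\sum_i\Inf_i(q)$. Fixing variable $i$ at random lowers $I(q)$ by $\Inf_i(q)$ in expectation. At a live node, this decrease is at least $\tau\Var(q)\ge(\tau/d)I(q)$. A live node also has $\|q\|_2^2\le(1+1/\tau)\Var(q)\le(2/\tau)I(q)$. Let $\mathcal A$ be the event that the input $U$ is still at a live node after $\ell=\lceil(d/\tau)\ln(4d/\tau)\rceil$ queries. Then
\[
\E[p(U)^2\one_{\mathcal A}]\le\frac2\tau\Big(1-\frac\tau d\Big)^{\ell}I(p)\le\frac12\|p\|_2^2 .
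\]
By Cauchy--Schwarz and Fact~\ref{fact:hyper},
\[
\tfrac12\|p\|_2^2\le\E[p(U)^2\one_{\neg\mathcal A}]\le3^d\|p\|_2^2\sqrt{\Pr[\neg\mathcal A]}.
\]
So the process stops within $\ell$ queries with probability at least $9^{-d}/4$. The same argument applies from any live node. Cutting the tree off after $\lceil4\cdot9^d\ln(1/\tau)\rceil$ blocks of $\ell$ queries proves the lemma.
\end{proof}

\subsubsection{The regular case.}

\begin{lemma}\label{lem:regular}
Let $q$ be regular, of degree at most $d$ and variance $1$. Let $\psi:\R\to\R$ have three continuous derivatives, each bounded by $B$ in absolute value. Then
\[
|\E\psi(q(x))-\E\psi(q(U))|\le2^{O(d)}B\,\big(\sqrt\tau+1/\sqrt t\big).
\]
\end{lemma}

\begin{proof}
Fix $h_1$, and let $V_j=h_1^{-1}(j)$ and $I_j=\sum_{i\in V_j}\Inf_i(q)$. Let $Y_j$ agree with $x$ on $V_1\cup\dots\cup V_j$ and with an independent uniform $U$ elsewhere. Given $h_2$ and $y$, each $Y_j$ is $4d$-wise independent.

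We compare $Y_{j-1}$ with $Y_j$. They have the same coordinates outside $V_j$, which we call $w$. Write $q=Q+R$, where $R$ consists of the monomials that meet $V_j$. Then $Q$ depends only on $w$, and $\|R\|_2^2\le\min\{1,I_j\}$. By Taylor's theorem,
\[
\big|\psi(Q+R)-\psi(Q)-\psi'(Q)R-\tfrac12\psi''(Q)R^2\big|\le B|R|^3/6 .
\]
Under either hybrid, Fact~\ref{fact:hyper} gives $\E|R|^3\le(\E R^2)^{1/2}(\E R^4)^{1/2}\le3^dI_j^{3/2}$.

It remains to compare $\E[\psi^{(a)}(Q)R^a]$ under the two hybrids, for $a=1,2$. Let $(c_S)$ be the multilinear coefficients of $R^a$. They vanish for $|S|>2d$, and $\sum_Sc_S^2\le9^d$. The monomials that avoid $V_j$ contribute equally under both hybrids. Those that meet $V_j$ contribute zero under $Y_{j-1}$.

Under $Y_j$, first average over the bits $y_{(j,\cdot)}$, on which $w$ does not depend. Say that a set $S$ meeting $V_j$ \emph{survives} if $h_2$ takes each value an even number of times on $S\cap V_j$. The other sets meeting $V_j$ average to zero. So the monomials that meet $V_j$ contribute at most
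\[
B\cdot\E\Big|\sum_{S\text{ survives}}c_S\prod_{i\in S\setminus V_j}w_i\prod_{i\in S\cap V_j}z_i\Big|
\]
in absolute value. Given $h_2$ and the other bits of $y$, the vector $(w,(z_i)_{i\in V_j})$ is $4d$-wise independent. The sum therefore has second moment $\sum_{S\text{ survives}}c_S^2$. If $S$ survives, then the first element of $S\cap V_j$ collides under $h_2$ with another element of $S$, and this has probability at most $2d/t^3$. The contribution is thus at most $B\,3^d\sqrt{2d/t^3}$.

Summing over $j\in[t]$ bounds the error for fixed $h_1$ by $3^dB\big(2\sqrt{2d/t}+\sum_jI_j^{3/2}\big)$. We have $\sum_jI_j\le d$, and pairwise independence gives $\E_{h_1}\sum_jI_j^2\le d\tau+d^2/t$. By Cauchy--Schwarz, $\E_{h_1}\sum_jI_j^{3/2}\le\sqrt{d(d\tau+d^2/t)}$, which completes the proof.
\end{proof}

\subsubsection{Putting it all together.}

Choose a small absolute constant $c>0$, and then a large absolute constant $C$. Set $\eta=(c\eps/d)^d$ and $\tau=(\eps/d)^{Cd}$. Take $D\ge1$ from Lemma~\ref{lem:tree}, and let $t$ be the least power of two with $t\ge D^2/\tau$. Then $m=(d/\eps)^{O(d)}$. Fix a smooth $\psi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[\eta,\infty)$, with its first three derivatives bounded by $B=O(\eta^{-3})$.

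Let $\rho$ be a concentrated or regular leaf of the tree for $p$. Let $H$ be the set of variables queried on the way to $\rho$, and let $\rho_i$ be their values. The function $h$ is injective on $H$ except with probability $D^2/m\le\tau$. When it is injective, obtain $y^*$ from $y$ by setting $y^*_{h(i)}=z_i\rho_i$ for $i\in H$. Otherwise let $y^*=y$. Put $x^*=\pi(y^*)$.

For fixed $z$ and fixed $h$ injective on $H$, the point $x$ reaches $\rho$ with probability $2^{-|H|}$. Conditioned on doing so, it is distributed as $x^*$. Hence
\begin{equation}\label{eq:leaf}
\Pr[x\text{ reaches }\rho\text{ and }p(x)\ge0]\ge2^{-|H|}\big(\Pr[p_\rho(x^*)\ge0]-\tau\big).
\end{equation}
Given $h$ and $y$, the coordinates of $x^*$ outside $H$ are $2d$-wise independent. Indeed, for nonempty $S\subseteq[n]\setminus H$ with $|S|\le2d$, the product $\prod_{i\in S}x^*_i$ equals $\pm\prod_{i\in S\cup S'}z_i$ for some $S'\subseteq H$ with $|S'|\le|S|$. It therefore has mean zero.

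\begin{claim}\label{clm:leaf}
$\Pr[p_\rho(x^*)\ge0]\ge\Pr[p_\rho(U)\ge0]-\eps/2$.
\end{claim}

\begin{proof}
This is trivial if $p_\rho$ is constant. If it is nonconstant and concentrated, then by Chebyshev's inequality each of $p_\rho(x^*)$ and $p_\rho(U)$ has the sign of $\E[p_\rho]$ except with probability $\tau$. The claim follows in this case.

If $p_\rho$ is regular, let $q=p_\rho/\sqrt{\Var(p_\rho)}$, viewed as a polynomial in all $n$ variables. The points $x$ and $x^*$ differ only on $T=\{i:h(i)\in h(H)\}$. Let $R$ consist of the monomials of $q$ that meet $T$. Given $h$, the difference $q(x^*)-q(x)=R(x^*)-R(x)$ has second moment at most $4\|R\|_2^2\le4\sum_{i\in T\setminus H}\Inf_i(q)$. Each $i\notin H$ lies in $T$ with probability at most $D/m\le\tau$. Hence $\E|q(x^*)-q(x)|\le2\sqrt{d\tau}$. By Lemma~\ref{lem:regular} and Fact~\ref{fact:anti},
\begin{align*}
\Pr[q(x^*)\ge0]&\ge\E\psi(q(x^*))\ge\E\psi(q(U))-2^{O(d)}B\sqrt\tau\\
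&\ge\Pr[q(U)\ge0]-O\big(d\eta^{1/d}+d\tau^{1/(8d)}\big)-2^{O(d)}\eta^{-3}\sqrt\tau .
\end{align*}
Our choice of $c$ and $C$ makes the loss at most $\eps/2$.
\end{proof}

Sum (\ref{eq:leaf}) over the concentrated and regular leaves. By Claim~\ref{clm:leaf} and Lemma~\ref{lem:tree},
\[
\Pr[p(x)\ge0]\ge\Pr[p(U)\ge0]-\eps/2-2\tau\ge\Pr[p(U)\ge0]-\eps.
\]
For the reverse inequality, apply this to $-p-\gamma$. If $\gamma>0$ is small enough, this polynomial is nonnegative at exactly those points of the cube where $p<0$. \qed

\section{A pseudorandom generator for degree-$d$ PTFs}\label{sec:prg}

Write $\ph(a)=\exp(\sqrt{-1}\,a)$. The main step toward Theorem~\ref{thm:prg} is the following.

\begin{theorem}\label{thm:phase}
For all $m\ge2$, $d\ge1$ and $0<\delta\le1/2$ there is an explicit generator $G$ with outputs in $\bits^m$ and seed length $O(d\,2^d\log m\log(m/\delta))$ such that $|\E_s\,\ph(p(G(s)))-\E\,\ph(p(U))|\le\delta$ for every real polynomial $p$ of degree at most $d$.
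\end{theorem}

\subsection{Proof of Theorem~\ref{thm:prg}, assuming Theorem~\ref{thm:phase}.}

First consider a real degree-$d$ polynomial $p$ on $\bits^m$. We can add a small positive constant and then perturb the coefficients to rationals, without changing the set where $p\ge0$. By Fact~\ref{fact:weights} we may then assume that $p$ is integer-valued and that $|p|<B$, for an integer $B$ with $\log B=m^{O(d)}$. Expanding the indicator of $\{0,\dots,B-1\}$ in the characters of $\Z/2B\Z$ gives
\[
\one[p(y)\ge0]=\sum_{a=0}^{2B-1}c_a\,\ph\big(\pi a\,p(y)/B\big),
\]
where in this formula $\pi$ is the usual constant. Here $c_0=1/2$, and summing a geometric series gives $|c_a|\le1/(2\min\{a,2B-a\})$ for $a\neq0$. So $\sum_a|c_a|=O(\log B)=m^{O(d)}$. Theorem~\ref{thm:phase} with $\delta=\eps/m^{O(d)}$ therefore fools all degree-$d$ PTFs on $\bits^m$ with error $\eps/2$.

Now take $m=(d/\eps)^{O(d)}$ and a random projection from Theorem~\ref{thm:project}, with error $\eps/2$. Apply the projection to the output of the generator above, using independent seeds. The total error is at most $\eps$. The seed length is
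\[
O(d\log n+\log m)+O\big(d\,2^d\log m\,(d\log m+\log(1/\eps))\big)=O(d\log n)+2^{O(d)}\log^2(1/\eps).
\]
For Gaussian inputs, take the Boolean generator on $n'=\poly(n,d,1/\eps)$ bits with error $\eps/2$. Compose it with the map $\Gamma$ of Section~\ref{sec:degd} and use (\ref{eq:gauss}). \qed

\subsection{Reusing one hash function.}

\begin{definition}
A function $P:\Sigma^r\to\R$ has \emph{block degree} at most $\ell$ if it is a sum of functions that each depend on at most $\ell$ of the $r$ arguments.
\end{definition}

As in (\ref{eq:key}), if we fix one argument in two ways and subtract, the block degree drops to at most $\ell-1$.

Let $\F$ be a finite field with $|\F|\ge8d$, and put $\gamma=8d/|\F|$ and $\Sigma=\F^2$. For $\phi:\F\to\F$, let $Z^\phi_r=((s_1,\phi(s_1)),\dots,(s_r,\phi(s_r)))\in\Sigma^r$, where $s_1,\dots,s_r$ are uniform in $\F$ and independent of each other and of $\phi$.

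\begin{lemma}\label{lem:reuse}
Let $r\ge1$ and $0\le\ell\le d$, and let $A\subseteq\F$ have size at most $2(d-\ell)$. Let $\phi:\F\to\F$ be a random function whose values at any $2\ell$ distinct points outside $A$ are independent and uniform. Then for all $r'\le r$ and all $P:\Sigma^{r'}\to\R$ of block degree at most $\ell$,
\[
\big|\E\,\ph(P(Z^\phi_{r'}))-\E\,\ph(P(U))\big|\le\eps_\ell:=8r^2\gamma^{2^{-\ell}} .
\]
\end{lemma}

\begin{proof}
We use induction on $\ell$. For $\ell=0$ the function $P$ is constant. For $\ell\ge1$, replace the blocks of $Z^\phi_{r'}$ by uniform blocks one at a time, starting from the last. Consider the step that replaces block $j$. The later blocks are already uniform and independent of everything else, so we may fix them. We then regard $P$ as a function of $Z\in\Sigma^{j-1}$ and $u\in\Sigma$. Put
\[
F(Z,u)=\ph(P(Z,u))-\E_{v\sim\Sigma}\,\ph(P(Z,v)).
\]
The error of this step is $\alpha=|\E\,F(Z^\phi_{j-1},(s,\phi(s)))|$, with $s$ uniform. Let $s'$ be an independent copy of $s$. Applying Cauchy--Schwarz over $\phi$ and $Z^\phi_{j-1}$ gives
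\begin{equation}\label{eq:cs}
\alpha^2\le\E_{s,s'}\ \E_{\phi,\,Z^\phi_{j-1}}\Big[F\big(Z^\phi_{j-1},(s,\phi(s))\big)\,\overline{F\big(Z^\phi_{j-1},(s',\phi(s'))\big)}\Big].
\end{equation}

For $u,u'\in\Sigma$, let $K(u,u')$ be the expectation of $F(Z,u)\overline{F(Z,u')}$ over a \emph{uniform} $Z\in\Sigma^{j-1}$. Since $\E_uF(Z,u)=0$ for every $Z$, the function $K$ has mean zero over independent uniform $u,u'$. Also, the function $Z\mapsto F(Z,u)\overline{F(Z,u')}$ is a signed sum of four averages of functions $\ph(P(Z,v)-P(Z,v'))$. Each of these exponents has block degree at most $\ell-1$.

Call $(s,s')$ \emph{good} if $s\ne s'$ and neither point lies in $A$. A pair is bad with probability at most $(2|A|+1)/|\F|\le\gamma/2$. Fix a good pair. The values $a=\phi(s)$ and $a'=\phi(s')$ are independent and uniform. Conditioned on them, $\phi$ satisfies the hypothesis of the lemma for $\ell-1$ and the set $A\cup\{s,s'\}$. By induction, the inner expectation in (\ref{eq:cs}) is within $4\eps_{\ell-1}$ of $\E_{a,a'}K((s,a),(s',a'))$.

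For a bad pair these two quantities differ by at most $8$, because $|F|\le2$. Averaging over $s,s'$ and using that $K$ has mean zero, we obtain
\[
\alpha^2\le4\eps_{\ell-1}+4\gamma\le36\,r^2\gamma^{2^{-(\ell-1)}}.
\]
There are at most $r$ steps, so the total error is at most $6r^2\gamma^{2^{-\ell}}\le\eps_\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:phase}.}

By padding we may assume that $m=2^k$. Let $\F$ have characteristic two, and let $G_0:\F\to\bits$ be the first bit of a field element, written as a sign. Let $\phi_1,\dots,\phi_k$ be independent uniformly random polynomials over $\F$ of degree less than $2d$. Each of them is a $2d$-wise independent function. Following \cite{Nis92}, define
\[
G_j(s)=\big(G_{j-1}(s),\,G_{j-1}(\phi_j(s))\big)\in\bits^{2^j}.
\]
The generator outputs $G_k(s)$ for uniform $s$. Its seed consists of $2dk+1$ field elements, and any one output bit can be computed with at most $k$ polynomial evaluations.

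Let $H_j$ be the concatenation of $G_j(s_1),\dots,G_j(s_r)$, where $r=m/2^j$ and the $s_i$ are independent and uniform. Then $H_0$ is uniform and $H_k$ is the output of the generator. Fix $j\ge1$ and $\phi_1,\dots,\phi_{j-1}$. The function
\[
P\big((s_1,a_1),\dots,(s_r,a_r)\big)=p\big(G_{j-1}(s_1),G_{j-1}(a_1),\dots,G_{j-1}(s_r),G_{j-1}(a_r)\big)
\]
has block degree at most $d$, since a monomial of $p$ reads at most $d$ blocks. Moreover $P(U)$ is distributed as $p(H_{j-1})$, and $P(Z_r^{\phi_j})$ is distributed as $p(H_j)$. Apply Lemma~\ref{lem:reuse} with $\ell=d$ and $A=\emptyset$, and sum over $j$. The total error is at most
\[
\sum_{j=1}^k8(m/2^j)^2\gamma^{2^{-d}}\le3m^2\big(8d/|\F|\big)^{2^{-d}}.
\]
This is at most $\delta$ for a suitable field with $\log|\F|=O(2^d\log(m/\delta))$. \qed

\section{A deterministic approximation algorithm for absolute moments}\label{sec:moments}

We now prove Theorem~\ref{thm:moments}. Assume $p\ne0$, and let $Y=|p(U)|^k$, $\mu=\E[Y]$ and $C=9^{dk}$.

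\begin{observation}\label{obs:moment}
We have $\E[Y^2]\le C\mu^2$ and $C^{-1/2}\le\mu\le W(p)^k$.
\end{observation}

\begin{proof}
The polynomial $g=p^k$ has degree at most $dk$. H\"older's inequality gives $\|g\|_2^2\le\|g\|_1^{2/3}\|g\|_4^{4/3}$. With Fact~\ref{fact:hyper} this yields $\|g\|_2\le3^{dk}\|g\|_1$, which is the first claim. The multilinear form of $g$ is nonzero and has integer coefficients, so $\|g\|_2\ge1$ and hence $\mu\ge3^{-dk}$. The upper bound on $\mu$ holds because $|p|\le W(p)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moments}.}

Let $J=40C/\eps^2$. For each power of two $T$ with $1\le T\le4C\,W(p)^k/\eps$, consider
\[
S_T=\frac TJ\sum_{j=1}^J\Pr[Y\ge jT/J].
\]
This is the expectation of $\min\{Y,T\}$ rounded down to a multiple of $T/J$. Let $a_j$ be the least positive integer with $a_j^k\ge jT/J$. The $j$-th probability equals $\Pr[p(U)\ge a_j]+\Pr[-p(U)\ge a_j]$. Estimate each of these two terms to within $\pm1/J$ by Theorem~\ref{thm:degd}. This gives an estimate of $S_T$ with error at most $2T/J$. Subtract $2T/J$ from it to obtain a value $v_T$ with
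\[
\E[\min\{Y,T\}]-5T/J\le v_T\le\mu .
\]
The algorithm outputs $\max_Tv_T$, which is at most $\mu$.

By Observation~\ref{obs:moment}, one of the values of $T$ lies in $[2C\mu/\eps,\,4C\mu/\eps)$. For this value,
\[
\mu-\E[\min\{Y,T\}]\le\E[Y^2]/T\le\eps\mu/2
\qquad\text{and}\qquad
5T/J\le\eps\mu/2.
\]
Hence the output is at least $(1-\eps)\mu$. The algorithm makes $J\cdot\poly(k,b,d\log n,\log(1/\eps))$ counting calls, each with error $1/J$ and with coefficients of polynomial bit length. The total time is $\poly(n^d,b)\cdot(2^k/\eps)^{2^{O(d)}}$. \qed

\begin{thebibliography}{GKM+11}
\small
\bibitem[AW85]{AW85} M.~Ajtai and A.~Wigderson. Deterministic simulation of probabilistic constant depth circuits. In \emph{FOCS}, 1985.
\bibitem[BNS92]{BNS92} L.~Babai, N.~Nisan, and M.~Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. \emph{J. Comput. Syst. Sci.}, 45, 1992.
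\bibitem[Bon70]{Bon70} A.~Bonami. \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Ann. Inst. Fourier}, 20, 1970.
\bibitem[CHL+26]{CHL+26} E.~Chattopadhyay, P.~Hatami, C.~H. Lee, S.~Lovett, A.~Tal, and E.~Viola. Exponential correlation bounds for polynomials. arXiv:2609.28839, 2026.
\bibitem[CW01]{CW01} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.}, 8, 2001.
\bibitem[CWS10]{CWS10} Y.~Chen, M.~Welling, and A.~Smola. Super-samples from kernel herding. In \emph{UAI}, 2010.
\bibitem[DDS13]{DDS13} A.~De, I.~Diakonikolas, and R.~Servedio. Deterministic approximate counting for degree-2 polynomial threshold functions. arXiv:1311.7105, 2013.
\bibitem[DS14]{DS14} A.~De and R.~Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. In \emph{STOC}, 2014.
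\bibitem[DSTW10]{DSTW10} I.~Diakonikolas, R.~Servedio, L.-Y. Tan, and A.~Wan. A regularity lemma, and low-weight approximators, for low-degree polynomial threshold functions. In \emph{CCC}, 2010.
\bibitem[FT87]{FT87} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. \emph{Combinatorica}, 7, 1987.
\bibitem[GKM+11]{GKM+11} P.~Gopalan, A.~Klivans, R.~Meka, D.~\v{S}tefankovi\v{c}, S.~Vempala, and E.~Vigoda. An FPTAS for \#Knapsack and related counting problems. In \emph{FOCS}, 2011.
\bibitem[GKM18]{GKM18} P.~Gopalan, D.~Kane, and R.~Meka. Pseudorandomness via the discrete Fourier transform. \emph{SIAM J. Comput.}, 47, 2018.
\bibitem[HKM14]{HKM14} P.~Harsha, A.~Klivans, and R.~Meka. Bounding the sensitivity of polynomial threshold functions. \emph{Theory of Computing}, 10, 2014.
\bibitem[KaL19]{KaL19} Z.~Karnin and E.~Liberty. Discrepancy, coresets, and sketches in machine learning. In \emph{COLT}, 2019.
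\bibitem[Kan12]{Kan12} D.~Kane. A structure theorem for poorly anticoncentrated Gaussian chaoses and applications to the study of polynomial threshold functions. In \emph{FOCS}, 2012.
\bibitem[Kan14]{Kan14} D.~Kane. A pseudorandom generator for polynomial threshold functions of Gaussian with subpolynomial seed length. In \emph{CCC}, 2014.
\bibitem[Kan15]{Kan15} D.~Kane. A polylogarithmic PRG for degree 2 threshold functions in the Gaussian setting. In \emph{CCC}, 2015.
\bibitem[KL18]{KL18} V.~Kabanets and Z.~Lu. Nisan--Wigderson pseudorandom generators for circuits with polynomial threshold gates. ECCC report, 2018.
\bibitem[KM22]{KM22} Z.~Kelley and R.~Meka. Random restrictions and PRGs for PTFs in Gaussian space. In \emph{CCC}, 2022.
\bibitem[KR18]{KR18} D.~Kane and S.~Rao. A PRG for Boolean PTF of degree 2 with seed length subpolynomial in $\eps$ and logarithmic in $n$. In \emph{CCC}, 2018.
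\bibitem[MOO10]{MOO10} E.~Mossel, R.~O'Donnell, and K.~Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. \emph{Ann. of Math.}, 171, 2010.
\bibitem[MZ13]{MZ13} R.~Meka and D.~Zuckerman. Pseudorandom generators for polynomial threshold functions. \emph{SIAM J. Comput.}, 42, 2013.
\bibitem[Nis92]{Nis92} N.~Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica}, 12, 1992.
\bibitem[OST20]{OST20} R.~O'Donnell, R.~Servedio, and L.-Y. Tan. Fooling Gaussian PTFs via local hyperconcentration. In \emph{STOC}, 2020.
\bibitem[ST21]{ST21} R.~Servedio and L.-Y. Tan. Deterministic approximate counting of polynomial threshold functions via a derandomized regularity lemma. In \emph{RANDOM}, 2021.
\bibitem[Vio09]{Vio09} E.~Viola. The sum of $d$ small-bias generators fools polynomials of degree $d$. \emph{Comput. Complexity}, 18, 2009.
\end{thebibliography}

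\appendix

\section{Definitions and Background}\label{sec:background}

\subsection{Basic probabilistic facts.}

The Kolmogorov distance is $\dk(X,Y)=\sup_\theta|\Pr[X\ge\theta]-\Pr[Y\ge\theta]|$. A random point of $\bits^n$ is \emph{$k$-wise independent} if every set of at most $k$ coordinates is uniform. Such a point gives each polynomial of degree at most $k$ its uniform expectation. A random function is $k$-wise independent if its values at any $k$ distinct points are independent and uniform.

Random polynomials of degree less than $k$ over a field of characteristic two give $k$-wise independent functions $[n]\to[t]$, for $t$ a power of two, from $O(k\log(nt))$ random bits. A generator is \emph{explicit} if it can be evaluated in time polynomial in its output length, its seed length and the reciprocal of its error.

\begin{fact}[Berry--Esseen]\label{fact:be}
If $x_1,\dots,x_r$ are independent uniform signs, then $(x_1+\dots+x_r)/\sqrt r$ is within Kolmogorov distance $1/\sqrt r$ of $\mathcal N(0,1)$.
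\end{fact}

\subsection{Facts about polynomials.}

For $q=\sum_S\hat q(S)\prod_{i\in S}x_i$, norms and variances refer to the uniform distribution on the cube, and $\Inf_i(q)=\sum_{S\ni i}\hat q(S)^2$. If $q$ has degree at most $d$, then $\Var(q)\le\sum_i\Inf_i(q)\le d\Var(q)$.

\begin{fact}[\cite{Bon70}]\label{fact:hyper}
If $q$ has degree at most $d$, then $\E[q(U)^4]\le9^d\,\E[q(U)^2]^2$.
\end{fact}

\begin{fact}[\cite{MOO10,CW01}]\label{fact:anti}
Let $q$ be multilinear of degree at most $d$, with variance $1$ and all influences at most $\tau$. Let $g\sim\mathcal N(0,1)^n$. Then $\dk(q(U),q(g))=O(d\tau^{1/(8d)})$, and $\Pr[|q(g)|\le\eta]=O(d\eta^{1/d})$ for every $\eta>0$. Consequently
\[
\Pr[|q(U)|\le\eta]=O\big(d\eta^{1/d}+d\tau^{1/(8d)}\big).
\]
\end{fact}

\begin{fact}[\cite{FT87}]\label{fact:weights}
Given $w\in\mathbb Q^r$ and a positive integer $N$, a deterministic polynomial-time algorithm finds $\bar w\in\Z^r$ with $\|\bar w\|_\infty\le2^{4r^3}N^{r(r+2)}$ such that $\sign(w\cdot v)=\sign(\bar w\cdot v)$ for all $v\in\Z^r$ with $\|v\|_1\le N-1$. Here $\sign(0)=0$.

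Take $w$ to be the coefficient vector of a rational degree-$d$ polynomial on $\bits^m$, so that $r\le(m+1)^d$, and take $N=r+1$. The result is a degree-$d$ polynomial with $m^{O(d)}$-bit integer coefficients that has the same sign at every point of the cube.
\end{fact}

\end{document}
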